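\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,top=3cm,bottom=3cm,left=2.5cm,right=2.5cm]{geometry}
\usepackage{amssymb,mathtools,microtype}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{setup}[thm]{Set-up}
\newtheorem{cons}[thm]{Construction}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}

\begin{document}

\title{The least degree of a configuration of limit cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{34C07, 34C05, 37C27}
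\keywords{Hilbert's sixteenth problem, configurations of limit cycles, Hilbert number, Smale's thirteenth problem}

\begin{abstract}
Consider $N$ disjoint simple closed curves in the plane, $L$ of which surround no other. A polynomial vector field whose limit cycles are arranged in this way has degree at least $L^{1/2}$. We prove that degree $60N^{1/2}$ always suffices. Using the recent disproof of the real $\tau$-conjecture, we prove that degree $L^{1/2}(N/L)^{o(1)}$ always suffices. Thus, on the polynomial scale, B\'ezout's theorem is the only restriction on the relative position of limit cycles.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In the second part of his 16th problem \cite{Hil02}, Hilbert asks two questions about the limit cycles of a real planar polynomial vector field of given degree: how many there can be, and how they can be placed. The first is the study of $H(D)$, the supremum of the number of limit cycles in degree at most $D$. This paper is about the second.

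A \emph{configuration} is a nonempty finite set $\cC$ of disjoint simple closed curves in $\Rr^2$, up to homeomorphisms of the plane. A curve of $\cC$ is \emph{innermost} if it surrounds no other curve of $\cC$. A vector field \emph{realizes} $\cC$ if the set of all its limit cycles is $\cC$. It \emph{contains} $\cC$ if some subset of its limit cycles is $\cC$. Let $\deg\cC$ be the least degree of a polynomial field realizing $\cC$, and let $\deg^-\cC\le\deg\cC$ be the least degree of one containing $\cC$. The question of position asks for these numbers. We determine them for every configuration, up to a factor subpolynomial in the number of curves.

\begin{thm}\label{thm:main}
Let $\cC$ be a configuration of $N$ curves, $L$ of which are innermost.
\begin{enumerate}
\item $\sqrt L\le\deg^-\cC\le\deg\cC\le60\sqrt N$.
\item For every $\eta>0$ there is a constant $C_\eta$, independent of $\cC$, such that
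\[
\deg\cC\le C_\eta\,\sqrt L\,\Big(\frac NL\Big)^{\eta}.
\]
\end{enumerate}
In both upper bounds the field can be chosen with finitely many singular points and exactly $N$ periodic orbits, all of them hyperbolic.
\end{thm}

The second theorem reduces the question of position to the question of number, whatever the true growth of $H$ may be. Let $h(k):=\min\{D:H(D)\ge k\}$.

\begin{thm}\label{thm:reduction}
There is an absolute constant $C$ such that, for $\cC,N,L$ as above,
\[
\max\big(\sqrt L,\,h(N)\big)\le\deg^-\cC\le C\,\sqrt L\;h\big(\lceil N/L\rceil\big)^{5/2}.
\]
\end{thm}

\begin{cor}\label{cor:all}
Let $q,\eta>0$. If $D$ is large enough, every configuration with at most $D^q$ curves, at most $D^{2-\eta}$ of them innermost, is realized in degree at most $D$.
\end{cor}

The exponent $2$ in the corollary is optimal. For example, in degree $D$ one can have $D^{2-\eta}$ separate nests of depth $D^{100}$ each. The case of a single nest shows that $H(D)$ eventually exceeds every power of $D$, so Smale's 13th problem \cite{Sma98} has a negative answer. The contrast with the first part of Hilbert's problem is sharp: a nest of $N\ge2$ ovals of an algebraic curve requires degree $2N$.

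Theorem~\ref{thm:main}(1) and Theorem~\ref{thm:reduction} use only classical results. Theorem~\ref{thm:main}(2) and Corollary~\ref{cor:all} also use the disproof of the real $\tau$-conjecture in the preprint \cite{Tau26}, which we state as Theorem~\ref{thm:tau} and do not reprove. We give no explicit value of $C_\eta$, and we do not determine the growth of $H$. If $H(D)$ is finite for all $D$, as announced in \cite{OAI26}, then the factor $(N/L)^\eta$ cannot be omitted.

\emph{Previous results.} Every configuration is realized in some degree; see \cite{Sve81}. Llibre and Rodr\'iguez \cite{LR04} gave the explicit bound $\deg\cC\le2(N+L)-1$, with algebraic limit cycles. Margalef-Bentabol and Peralta-Salas \cite{MP16} prescribed periods, multiplicities and stabilities as well. We know of no earlier bound for general configurations that is sublinear in $N$. By Theorem~\ref{thm:main}(1), the maximum of $\deg\cC$ over configurations of $N$ curves has order exactly $\sqrt N$.

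On the question of number, Christopher and Lloyd \cite{CL95} obtained the order $D^2\log D$, and Qin and Sun \cite{QS26} the order $D^2\log^2D$. Liu, Qin and Sun \cite{LQS26} reached $D^{2.221004}$, and Lundberg \cite{Lun26} reached $D^4$. Each of these constructions produces one particular type of configuration.

\emph{Idea of the proof.} We first collapse long chains of nested curves, so that $O(L)$ curves remain. These are realized as ovals on different levels of one polynomial $G$ of degree $O(\sqrt L)$. We then perturb the Hamiltonian field of $G$ near finitely many points of the ovals. After magnification, the perturbation at each point becomes a prescribed \emph{plug}, that is, a rational field which is horizontal at infinity. The return map along an oval becomes a composition of the transition maps of its plugs. The degree grows only like the square root of the total number of plugs. Away from the plugs $G$ increases along orbits, which excludes unwanted cycles.

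It remains to find plugs whose composition has a prescribed, large number of fixed points. For Theorem~\ref{thm:reduction} we cut open an arbitrary field with many limit cycles. For Theorem~\ref{thm:main}(2) we convert a short formula with many real roots into a short composition of flows.

Several ideas are borrowed. The division into one-dimensional words and a planar host is that of \cite{LQS26}. So are the use of first variations, their exponentiation by conjugating a steep flow, and the multiplication of zeros by composition. The degree reduction near the curve $y=x^n$ is taken from \cite{Lun26}. Slowing down a center to strengthen a perturbation locally appears in \cite{GPT08,DMT25,Lun26}. The evaluation of formulas by commutators is in the spirit of \cite{BC92}.

\emph{Structure.} Section~\ref{sec:frame} states the ingredients and derives the results above from them. Section~\ref{sec:skeleton} constructs $G$, and Section~\ref{sec:compiler} constructs the words. Section~\ref{sec:hostA} inserts plugs into the Hamiltonian field, and Section~\ref{sec:hostB} constructs the two kinds of plugs.

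\section{The reduction to three theorems}\label{sec:frame}

\subsection{Configurations and forests}

A limit cycle is an isolated periodic orbit. It is \emph{hyperbolic} if the derivative of its Poincar\'e map differs from $1$. We use two facts from Poincar\'e--Bendixson theory: a periodic orbit surrounds a singular point, and it meets a transversal arc at most once.

Inclusion of interiors turns a configuration into a rooted forest whose leaves are the innermost curves. By the Schoenflies theorem the forest determines the configuration.

\begin{lem}\label{lem:forest}
Let $\cC$ have $N$ curves, $L$ of them innermost.
\begin{enumerate}
\item $\deg^-\cC\ge\sqrt L$.
\item For every integer $b\ge1$, the forest of $\cC$ arises from a forest with at most $2L+N/b$ vertices by replacing each vertex with a chain of between $1$ and $b$ vertices.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let a field of degree $D$ contain $\cC$. The greatest common divisor of its components does not vanish on a periodic orbit, so we may divide by it. There are then at most $D^2$ singular points. The innermost curves bound $L$ disjoint discs, and each disc contains a singular point.

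(2) At most $L-1$ vertices have two or more children. Delete the edges from these vertices to their children. What remains is a union of at most $2L-1$ chains, since the lowest vertex of each chain is a leaf or one of these vertices. Cut a chain with $l$ vertices into $\lceil l/b\rceil\le1+l/b$ pieces of size at most $b$, and contract the pieces.
\end{proof}

A \emph{regular oval} of a polynomial $G$ is a compact component of a level set on which $\nabla G\ne0$. A finite set $Q\subset\Rr^2$ is \emph{$d$-free} if every function on $Q$ extends to a polynomial of degree at most $d$. This condition is open and passes to subsets. If $Q$ is nonempty and $d$-free, there are polynomials $\lambda_q$ $(q\in Q)$ with
\begin{equation}\label{eq:lagrange}
\deg\lambda_q\le d,\qquad\lambda_q(q')=\delta_{qq'},\qquad\textstyle\sum_q\lambda_q\equiv1 .
\end{equation}
The last identity is obtained by replacing one $\lambda_q$ with $1$ minus the sum of the others.

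\subsection{Words and plugs}

A function has \emph{$z$ sign changes} if it takes nonzero values of alternating signs at some $z+1$ increasing points. A fixed point $u$ of a map $R$ is \emph{simple} if $R'(u)\ne1$. We write $T_\mu(u):=u+\mu$.

\begin{defn}
A \emph{letter} is the time-one map $\operatorname{Fl}(p)$ of $\dot u=p(u)$, where $p$ is a real polynomial of degree at most $3$. A \emph{word} of length $m$ is a composition of $m$ letters, taken on the open interval where it is defined.
\end{defn}

Increasing affine maps are letters. The inverse of a word is a word of the same length.

\begin{defn}
Let $e\ge3$ and $\Omega:=1+s^2+u^2$. A \emph{plug of order $e$} is a vector field
\[
\big(1+A\,\Omega^{-e}\big)\,\partial_s+B\,\Omega^{-e}\,\partial_u,\qquad A,B\in\Rr[s,u],\quad\deg A,\deg B\le2e-3 .
\]
It is \emph{plain} if $A=0$.
\end{defn}

A plug equals $\partial_s+O(\Omega^{-3/2})$. For large $|s|$ its orbits are therefore graphs over $s$, and the slope and its $u$-derivative are $O(|s|^{-3})$ uniformly in $u$. In the variable $1/s$ the equation of these graphs is analytic at $1/s=0$. So each $u_-\in\Rr$ is the limit of $u$, as $s\to-\infty$, along exactly one orbit. If this orbit continues to $s=+\infty$ with limit $u_+$, we put $\Phi(u_-):=u_+$.

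The \emph{transition map} $\Phi$ is analytic on an open set. It is the $C^1_{\rm loc}$ limit, as $S\to\infty$, of the transitions from $s=-S$ to $s=S$. For a plain plug, $\Phi$ is an increasing diffeomorphism of $\Rr$ that depends analytically on $B$. Integration of the bound on the slope gives in this case
\begin{equation}\label{eq:plain}
|\Phi(u)-u|\le C/(1+u^2),
\end{equation}
with $C$ locally uniform in $B$.

\begin{defn}
A \emph{weight vector} is a tuple $\alpha=(\alpha_1,\dots,\alpha_m)$ of positive numbers with sum $1$. Given $m$ plugs with transition maps $\Phi_1,\dots,\Phi_m$, the \emph{model return map} with weights $\alpha$ and \emph{drift} $\mu$ is
\[
R:=T_{\alpha_m\mu}\circ\Phi_m\circ\dots\circ T_{\alpha_1\mu}\circ\Phi_1 .
\]
\end{defn}

\subsection{The main ingredients}

\begin{thm}\label{thm:skeleton}
Let $\mathcal F$ be a forest with $P\ge1$ vertices, let $m\ge2$, and let $n:=\lceil\sqrt{mP}\rceil$. There exist a polynomial $G$ of degree at most $2n$ with finitely many critical points, disjoint regular ovals $\gamma_1,\dots,\gamma_P$ of $G$ with forest $\mathcal F$, and a $(2n-2)$-free set consisting of $m$ points of each oval.
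\end{thm}

\begin{thm}\label{thm:compiler}
For every $\eta>0$ there is $C'_\eta$ such that for every integer $k\ge1$ there is a word $W$ of length at most $C'_\eta k^\eta$ for which $W-\id$ has $2k$ sign changes.
\end{thm}

\begin{thm}\label{thm:host}
Let $\gamma_1,\dots,\gamma_P$ be disjoint regular ovals of a polynomial $G$, and let $Q$ be a $d$-free set consisting of $m$ points of each oval. There are disjoint annular neighbourhoods $\cN_j$ of $\gamma_j$ and weight vectors $\alpha_j\in\Rr^m$ with the following property.

For each $j$ let $R_j$ be a model return map with weights $\alpha_j$, drift $\mu_j>0$ and plugs of order $e$, and suppose that $R_j$ has $k_j$ simple fixed points. Then there are polynomial fields $X_\epsilon$ of degree at most $e(4d+2)+\deg G-1$ such that for small $\epsilon>0$:
\begin{enumerate}
\item For each $j$, the field $X_\epsilon$ has $k_j$ hyperbolic limit cycles that go once around $\cN_j$. They tend to $\gamma_j$ in the Hausdorff distance as $\epsilon\to0$.
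\item If all plugs are plain and the maps $R_j$ have no further fixed points, then $X_\epsilon$ has no further periodic orbits, and its singular points are the critical points of $G$.
\end{enumerate}
\end{thm}

Two propositions supply the plugs.

\begin{prop}\label{prop:tuning}
Let $W$ be a word of length at most $m-1$ such that $W-\id$ has $2k$ sign changes. Let $1\le k'\le k$ and let $\alpha\in\Rr^m$ be a weight vector. Then some model return map with weights $\alpha$, positive drift and plain plugs of order $3$ has exactly $2k'$ fixed points, all simple.
\end{prop}

\begin{prop}\label{prop:opening}
If $H(D)\ge k\ge1$, there exist $\mu>0$ and a plug of order $O(D)$ with transition map $\Phi$ such that $T_\mu\circ\Phi$ has at least $k/(2D^3)$ simple fixed points.
\end{prop}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The lower bound is Lemma~\ref{lem:forest}(1). For the upper bounds, let $m\ge2$ and let $W$ be a word of length at most $m-1$ such that $W-\id$ has $2k$ sign changes. Suppose that the forest of $\cC$ arises from a forest $\mathcal F$ with $P$ vertices by replacing the $j$-th vertex with a chain of $k_j$ vertices, $1\le k_j\le2k$. We claim that a field of the required kind exists in degree at most $30n$, where $n=\lceil\sqrt{mP}\rceil$.

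Take $G,\gamma_j,Q$ from Theorem~\ref{thm:skeleton}, with $d=2n-2$, and take the weights $\alpha_j$ from Theorem~\ref{thm:host}. Proposition~\ref{prop:tuning} gives maps $R_j$ with exactly $2\lceil k_j/2\rceil$ fixed points, all simple. By Theorem~\ref{thm:host} with $e=3$, the periodic orbits of $X_\epsilon$ are exactly $2\lceil k_j/2\rceil$ hyperbolic cycles going around each $\cN_j$. Moreover $\deg X_\epsilon\le26n-19$.

For each odd $k_j$, select one cycle in $\cN_j$ and a point on it that tends to a point of $Q\cap\gamma_j$ as $\epsilon\to0$. For small $\epsilon$ these points form a $d$-free set $Q'$. If $Q'$ is nonempty, take $\lambda'_q$ as in \eqref{eq:lagrange} for $Q'$ and multiply $X_\epsilon$ by
\[
\textstyle\sum_{q\in Q'}\lambda'_q(z)^2\,|z-q|^2 .
\]
This polynomial is nonnegative, vanishes exactly on $Q'$, and has degree at most $4n-2$. It destroys the selected cycles, creates no periodic orbit, and preserves the Poincar\'e maps of the other cycles. Now $k_j$ nested cycles remain in each $\cN_j$, so the field realizes $\cC$. This proves the claim.

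For (1), let $\mathcal F$ be the forest of $\cC$ itself, $k=1$, $m=2$ and $W=\operatorname{Fl}(u^2-1)$. Then $30\lceil\sqrt{2N}\rceil\le60\sqrt N$.

For (2), let $k=\lceil N/L\rceil\le2N/L$. Lemma~\ref{lem:forest}(2) with $b=2k$ gives $P\le3L$. Theorem~\ref{thm:compiler} with exponent $2\eta$ gives $m=O_\eta(k^{2\eta})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
The lower bound follows from Lemma~\ref{lem:forest}(1) and the definition of $h$. Let $k=\lceil N/L\rceil$, $D=h(k)\ge2$ and $b=\lceil k/(2D^3)\rceil$. Lemma~\ref{lem:forest}(2) gives a forest with $P\le2L+2LD^3\le3LD^3$ vertices. Apply Theorem~\ref{thm:skeleton} to it with $m=2$.

On each oval use the plug of Proposition~\ref{prop:opening}, followed by the plug $\partial_s$. For any weights the model return map is $T_\mu\circ\Phi$, which has at least $b$ simple fixed points. Theorem~\ref{thm:host}(1) yields a field containing $\cC$, of degree $O(D\sqrt P)=O(\sqrt L\,D^{5/2})$.
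\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:all}]
Theorem~\ref{thm:main}(2) with exponent $\eta/(4q)$ bounds the degree by a constant times $D^{1-\eta/2}D^{\eta/4}$. This is at most $D$ for large $D$.
\end{proof}

\section{The skeleton}\label{sec:skeleton}

We use the theorem of Davis \cite{Dav57}: if $v_1<v_2>v_3<\cdots$ is a finite alternating sequence of length $r$, then there is a real polynomial of degree $r+1$ with $r$ real critical points whose critical values, read from left to right, are $v_1,\dots,v_r$.

\begin{lem}\label{lem:potential}
For every forest with $l$ leaves there is a polynomial $w(x)$ of degree $2l$ such that some disjoint regular ovals of $v^2+w(x)$ form this forest.
\end{lem}

\begin{proof}
Number the leaves so that the leaves below any vertex are consecutive. Let $g_j$ be the number of vertices in the subtree of the vertex $j$. For $1\le i<l$ let $c_i:=g_j-\frac12$, where $j$ is the lowest common ancestor of the leaves $i$ and $i+1$. If there is no common ancestor, let $c_i$ be larger than all $g_j$. Choose $w$ with critical values $0,c_1,0,\dots,c_{l-1},0$. Its $l$ minima correspond to the leaves.

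Fix a vertex $j$. We have $c_i<g_j$ if both leaves $i,i+1$ lie below $j$, and $c_i>g_j$ if exactly one does. So one component $I_j$ of $\{w<g_j\}$ contains exactly the minima of the leaves below $j$. As $g_j$ is not a critical value, the part of $\{v^2+w=g_j\}$ over $\overline{I_j}$ is a regular oval.

If $j$ is strictly below $j'$, then $g_j<g_{j'}$ and $\overline{I_j}\subset I_{j'}$, so the ovals are nested. If $j$ and $j'$ are incomparable, then $I_j$ and $I_{j'}$ contain disjoint nonempty sets of minima. Being components of regular sublevel sets, they have disjoint closures.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:skeleton}]
Take $w$ from Lemma~\ref{lem:potential}. Then $\deg w\le2P\le n^2$ and $n\ge2$. On each oval choose $m$ points, so that all $mP$ abscissae are distinct. Let $l_q(x)$ be the Lagrange polynomials of these abscissae; their degrees are less than $n^2$.

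For a polynomial $f(x)$ of degree at most $n^2$, define $f^\sharp(x,y)$ by replacing each $x^{an+b}$, $0\le b<n$, with $y^ax^b$, as in \cite[Lemma~6]{Lun26}. Then $\deg f^\sharp\le2n-2$ and $f^\sharp(x,x^n)=f(x)$. Put
\[
G:=\delta^{-2}(y-x^n)^2+w^\sharp(x,y),\qquad\Psi(x,v):=(x,\,x^n+\delta v).
\]
The map $\Psi$ is a diffeomorphism of the plane. As $\delta\to0$ we have $G\circ\Psi\to v^2+w(x)$ and $l_q^\sharp\circ\Psi\to l_q(x)$ in $C^1_{\rm loc}$. Hence for small $\delta$ the ovals persist as regular ovals of $G\circ\Psi$, with the same forest. Move the chosen points slightly onto the new ovals and apply $\Psi$. The matrix of the values of the $l_q^\sharp$ at the resulting points is close to the identity, so these points form a $(2n-2)$-free set.

Finally, add a small generic linear function to $G$ and move the ovals and the points with it. The properties above persist. By Sard's theorem all critical points become nondegenerate. They then form a discrete algebraic set, which is finite.
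\end{proof}

\section{The compiler}\label{sec:compiler}

Koiran's real $\tau$-conjecture \cite{Koi11} predicted a polynomial bound for the number of real roots of a sum of products of sparse polynomials. We use its failure in the following form.

\begin{thm}[{\cite[Theorem~1.1 and Section~5.1]{Tau26}}]\label{thm:tau}
For every $c$ there are positive integers $a,r,t$ with $art\ge2$ and real polynomials $f_{ij}$ in one variable, each with at most $t$ monomials, such that $F=\sum_{i=1}^a\prod_{j=1}^rf_{ij}$ is nonzero and has more than $(art)^c$ distinct real roots.
\end{thm}

\subsection{First variations}

A \emph{generator} is the time-$\xi$ map $E_{\lambda,\xi}$ of the field $e^{\lambda x}\partial_x$, for some $\lambda,\xi\in\Rr$. A \emph{family of length $n$} on a compact interval $K$ is a smooth map $(\xi,x)\mapsto W_\xi(x)$, defined near $\{0\}\times K$, such that $W_0=\id$ and each $W_\xi$ is a composition of at most $n$ generators. Its \emph{variation} is $\partial_\xi W_\xi|_{\xi=0}$.

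For $n\ge1$ let $\cA_n$ be the set of $f\in C^\infty(\Rr)$ that are, on every compact interval, $C^\infty$ limits of variations of families of length $n$. The set $\cA_n$ is closed under limits and scalar multiples. Composition of families gives $\cA_n+\cA_{n'}\subset\cA_{n+n'}$. The functions $e^{\lambda x}$, including the constant $1$, lie in $\cA_1$.

\begin{lem}\label{lem:calculus}
If $f,g\in\cA_n$, then $e^f\in\cA_{8n}$ and $fg\in\cA_{40n}$.
\end{lem}

\begin{proof}
Let $U$ be a composition of $n'$ generators. Replacing a family $W_\xi$ by $U^{-1}\circ W_\xi\circ U$ adds $2n'$ to its length and changes its variation $\varphi$ into $U^*\varphi:=(\varphi\circ U)/U'$.

Fix $K$, and let $W_\xi$ be a family of length $n$ with variation $f_0$ on a larger interval. For large $\lambda$ put $U=W_{1/\lambda}$. Then
\[
\varphi:=U^*e^{\lambda x}=e^{\lambda x}\psi,\qquad\psi:=\frac{\exp\big(\lambda(U-\id)\big)}{U'},
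\]
is the variation of a family of length $2n+1$. As $\lambda\to\infty$ we have $\psi\to e^{f_0}$ in $C^\infty$. For small $\zeta\ne0$, the function $(E_{-\lambda,\zeta}^*\varphi-\varphi)/(2\lambda\zeta)$ is the variation of a family of length $4n+4$ on $K$. As $\zeta\to0$ it tends to
\[
\frac{e^{-\lambda x}(\varphi'+\lambda\varphi)}{2\lambda}=\psi+\frac{\psi'}{2\lambda}.
\]
Letting $\lambda\to\infty$ and then $f_0\to f$, we get $e^f\in\cA_{4n+4}\subset\cA_{8n}$.

Consequently $f^2=\lim_{\tau\to0}2(e^{\tau f}-1-\tau f)/\tau^2$ lies in $\cA_{10n}$. The identity $4fg=(f+g)^2-(f-g)^2$ gives the second assertion.
\end{proof}

\begin{lem}\label{lem:amplify}
For every integer $c\ge3$ there is an integer $\varsigma\ge2$ such that, for all $i\ge0$, the set $\cA_{2\varsigma^{15i}}$ contains a function with $\varsigma^{(c-2)i}$ sign changes.
\end{lem}

\begin{proof}
Take $F$ from Theorem~\ref{thm:tau} and let $\varsigma=art$. After changing the sign of the variable if necessary, $F(e^v)$ has $z_0\ge(\varsigma^c-1)/2$ real zeros. After changing the sign of $F$ if necessary, it is positive on at least half of the $z_0-1$ gaps between them. So for small $\delta>0$ the function $\Theta(v):=F(e^v)-\delta$ has $z:=\varsigma^{c-2}\le z_0-1$ sign changes.

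Let $f\in\cA_n$. By Lemma~\ref{lem:calculus}, each $f_{ij}(e^f)$ lies in $\cA_{8tn}$. Multiplying $r$ factors along a balanced binary tree costs a factor $40^{\lceil\log_2r\rceil}\le40r^6$. As $320\,ar^6tn+1\le\varsigma^{15}n$, we obtain $\Theta\circ f\in\cA_{\varsigma^{15}n}$.

Suppose that $f$ alternates in sign at $x_0<\dots<x_l$ and that $\Theta$ alternates at $v_0<\dots<v_z$. Choose $\Lambda>0$ so that all numbers $\Lambda|f(x_j)|$ exceed $\max(|v_0|,|v_z|)$. On each interval $(x_{j-1},x_j)$ the function $\Lambda f$ takes the values $v_0,\dots,v_z$ successively, in this or the reverse order. Thus $\Theta\circ(\Lambda f)$ has $lz$ sign changes. The lemma follows by induction, starting from $e^x-1\in\cA_2$.
\end{proof}

\subsection{From generators to letters}

\begin{lem}\label{lem:letters}
In the coordinate $u=e^x$, every generator is a locally uniform limit of words of length at most $13$.
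\end{lem}

\begin{proof}
For $\nu>0$ let $S_\nu(u):=-u^{-\nu}$ on $(0,\infty)$, and let $p(u):=u(1-u)(1+(\nu-1)u)$. On $(0,1)$ we have $p>0$, and $1/p$ has a primitive
\[
\log u-\nu^{-1}\log(1-u)+\varrho(u),
\]
with $\varrho$ continuous on $[0,1]$. The letter $\operatorname{Fl}(\tau p)$ increases this primitive by $\tau$. For $\tau=-(1+\nu^{-1})\log\delta+\varrho(1)-\varrho(0)$ it follows that
\[
\big(\operatorname{Fl}(\tau p)(\delta u)-1\big)/\delta\longrightarrow S_\nu(u)\qquad(\delta\to0^+),
\]
locally uniformly in $u>0$. Hence $S_\nu$ is a limit of words of length $3$. By monotonicity, so is $S_\nu^{-1}$. The power $u^\nu=S_1^{-1}\circ S_\nu(u)$ is a limit of words of length $6$.

In the coordinate $u$, the generator $E_{\nu,\xi}$ is $S_\nu^{-1}\circ T_{\nu\xi}\circ S_\nu$, the generator $E_{-\nu,\xi}$ is $u\mapsto(u^\nu+\nu\xi)^{1/\nu}$, and $E_{0,\xi}$ is linear.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compiler}]
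Choose an integer $c\ge3$ with $15/(c-2)\le\eta$, and let $i$ be minimal with $\varsigma^{(c-2)i}\ge2k$. Then $\varsigma^{15i}\le\varsigma^{15}(2k)^\eta$. Sign changes survive small uniform perturbations. So by Lemma~\ref{lem:amplify}, the variation of some family $W_\xi$ of length $2\varsigma^{15i}$ has $2k$ sign changes. The same holds for $W_\xi-\id$ with a small $\xi>0$. Pass to the coordinate $u$ and approximate each generator by Lemma~\ref{lem:letters}. This gives the required word, of length at most $26\varsigma^{15i}$.
\end{proof}

\section{The host I: the field and its return maps}\label{sec:hostA}

\subsection{The field}

\begin{setup}
Let $G,\gamma_j,Q$ be as in Theorem~\ref{thm:host}, let $g_j$ be the value of $G$ on $\gamma_j$, and let $J(v_1,v_2):=(-v_2,v_1)$. Orient $\gamma_j$ by $J\nabla G$. Parametrize it by $\theta\in\Rr/\ell_j\mathbb Z$, where $d\theta$ is $|\nabla G|$ times arc length. Extend $\theta$ to be constant on the gradient lines of $G$. Then $(\theta,G)$ are coordinates on disjoint compact annuli $\cN_j$ around the $\gamma_j$, each bounded by two level curves.

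In these coordinates a field $VJ\nabla G+U\nabla G$ reads
\begin{equation}\label{eq:coords}
\dot\theta=\omega V,\qquad\dot G=\omega\,a\,U,
\end{equation}
where $\omega:=d\theta(J\nabla G)$ and $a:=|\nabla G|^2/\omega$ are smooth and positive, and $a=1$ on $\gamma_j$.

Let $q_{j1},\dots,q_{jm}$ be the points of $Q\cap\gamma_j$ in cyclic order. Define $\alpha_j$ by letting $\ell_j\alpha_{ji}$ be the $\theta$-length of the arc from $q_{ji}$ to the next point.
\end{setup}

\begin{cons}
Let the maps $R_j$ be given, and put $c_j:=\ell_j/\mu_j$. For $q=q_{ji}$ let $(A_q,B_q)$ be the $i$-th plug of $R_j$, and define the affine functions
\[
s_q(z):=d\theta_q(z-q)/c_j,\qquad u_q(z):=dG_q(z-q)/c_j .
\]
With $\lambda_q$ as in \eqref{eq:lagrange} and $0<\epsilon\le1$, put
\begin{gather*}
\Pi:=\sum_{q\in Q}\lambda_q^4\,(s_q^2+u_q^2),\qquad\Delta:=\Pi+\epsilon^2,\qquad K_q:=\frac{\epsilon^2\lambda_q^4}{\Delta},\\
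\widehat A_q:=K_q^e\,A_q\Big(\frac{s_q}\epsilon,\frac{u_q}\epsilon\Big),\qquad
\widehat B_q:=K_q^e\,B_q\Big(\frac{s_q}\epsilon,\frac{u_q}\epsilon\Big),\\
X_\epsilon:=\Delta^e\Big[\Big(1+\sum_q\widehat A_q\Big)J\nabla G+\Big(\epsilon+\sum_q\widehat B_q\Big)\nabla G\Big].
\end{gather*}
\end{cons}

The field $X_\epsilon$ is polynomial, of degree at most $e(4d+2)+\deg G-1$. All constants below are independent of $\epsilon$.

\begin{lem}\label{lem:decay}
Let $F$ be $\widehat A_q$ or $\widehat B_q$, and let $\varrho:=1+|z-q|/\epsilon$. Then $|F|\le C\varrho^{-3}$ on $\Rr^2$, and $\epsilon|\nabla F|\le C\varrho^{-3}$ on every compact set.
\end{lem}

\begin{proof}
The forms $s_q,u_q$ are independent, so $\Delta\ge c\,\lambda_q^4|z-q|^2$ for some $c>0$. Also $K_q\le\lambda_q^4\le C$ for $|z-q|\le1$. Hence $K_q\le C\varrho^{-2}$ on $\Rr^2$. The other factor of $F$ is $O(\varrho^{2e-3})$, and so is $\epsilon$ times its gradient. This proves the first bound. For the second it suffices to show that $\epsilon|\nabla K_q^e|\le C\varrho^{-2e}$.

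On a compact set $|\nabla\Pi|\le C\sqrt\Pi$, because $\Pi$ is smooth and nonnegative. Thus $\epsilon|\nabla\Delta|\le C\Delta$, and
\[
\epsilon|\nabla K_q^e|\le CK_q^e+C\epsilon\,K_q^{e-1/4}(\epsilon^2/\Delta)^{1/4}\le C\varrho^{-2e}\big(1+\epsilon\varrho^{1/2}\big).
\]
The last factor is bounded on compact sets.
\end{proof}

\subsection{The return maps}

Fix $j$. On $\cN_j$ put $u:=(G-g_j)/(c_j\epsilon)$, and near $q\in Q\cap\gamma_j$ put $s:=(\theta-\theta(q))/(c_j\epsilon)$. Let
\[
\beta(\theta):=\sum_{q\in Q\cap\gamma_j}\big(1+|\theta-\theta(q)|/\epsilon\big)^{-3},
\]
with distances measured on the circle. Note that $\epsilon^3=O(\beta)$. So Lemma~\ref{lem:decay} gives, for all $q\in Q$, including the points on other ovals,
\begin{equation}\label{eq:beta}
|\widehat A_q|+|\widehat B_q|+|\partial_u\widehat A_q|+|\partial_u\widehat B_q|\le C\beta\qquad\text{on }\cN_j .
\end{equation}

\begin{lem}\label{lem:return}
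Let $I$ be a finite union of compact intervals in the domain of $R_j$, and let $\delta>0$. Suppose that $S$ is large, and that $\epsilon$ is small in terms of $S$. Then the orbits of $X_\epsilon$ that start on the section $s=-S$ at $q_{j1}$, with $u\in I$, go once around $\cN_j$ with $u=O(1)$. Their return map is within $\delta$ of $R_j$ in $C^1(I)$.
\end{lem}

\begin{proof}
\emph{Passage through a plug.} Near $q\in Q\cap\gamma_j$ we have $\Pi=s_q^2+u_q^2+O(|z-q|^3)$. Therefore, in the coordinates $(s,u)$ and in $C^1_{\rm loc}$,
\[
s_q/\epsilon\to s,\qquad u_q/\epsilon\to u,\qquad K_q\to\Omega^{-1},\qquad a\to1\qquad(\epsilon\to0).
\]
The terms of the other points of $Q$ tend to $0$ in $C^1_{\rm loc}$ by Lemma~\ref{lem:decay}. By \eqref{eq:coords}, the field $X_\epsilon$ divided by the positive function $\omega\Delta^e/(c_j\epsilon)$ tends in $C^1_{\rm loc}$ to the plug $(A_q,B_q)$. For large $S$ the lines $s=\pm S$ are transversal to this plug. So the transition of $X_\epsilon$ from $s=-S$ to $s=S$ tends in $C^1_{\rm loc}$ to that of the plug.

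\emph{Passage between plugs.} From $s=S$ at one point to $s=-S$ at the next we have $\beta=O(S^{-3})$, so $\dot\theta>0$. By \eqref{eq:coords} and \eqref{eq:beta}, for bounded $u$,
\begin{equation}\label{eq:scalar}
\frac{du}{d\theta}=\frac{a}{c_j}\cdot\frac{1+\epsilon^{-1}\sum_q\widehat B_q}{1+\sum_q\widehat A_q}=\frac1{c_j}+O\Big(\epsilon+\frac\beta\epsilon\Big),
\end{equation}
and the $u$-derivative of the error term obeys the same bound. The integral of $\epsilon+\beta/\epsilon$ over this arc is $O(\epsilon+S^{-2})$. The arc following $q_{ji}$ has length $\ell_j\alpha_{ji}-O(S\epsilon)$. By Gronwall's inequality, the transition along it is within $O(S\epsilon+S^{-2})$ of $T_{\alpha_{ji}\mu_j}$ in $C^1$.

Compose these $2m$ transitions. Let $\epsilon\to0$ and then $S\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:host}]
(1) Simple fixed points persist under $C^1$-small perturbations. By Lemma~\ref{lem:return} they give distinct hyperbolic cycles that go once around $\cN_j$, with $G-g_j=O(\epsilon)$.

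(2) Now all $\widehat A_q$ vanish. Since $J\nabla G$ and $\nabla G$ are orthogonal, $X_\epsilon$ vanishes exactly at the critical points of $G$. By the global bound of Lemma~\ref{lem:decay}, $\epsilon+\sum_q\widehat B_q>0$ outside the discs of radius $C\epsilon^{2/3}$ centred at the points of $Q$. So $G$ increases strictly along nonconstant orbits outside these discs. Every periodic orbit therefore meets one of them, say one centred on $\gamma_j$.

On $\cN_j$ we have $\dot\theta>0$, and the first equality of \eqref{eq:scalar} holds throughout $\cN_j$. Since $\int\beta\,d\theta=O(\epsilon)$, the coordinate $u$ varies by at most a constant $C_1$ during one turn. So the orbit stays within $O(\epsilon^{2/3})$ of $\gamma_j$ for a full turn. It closes up after this turn, because it meets a transversal $\{\theta=\mathrm{const}\}$ only once.

Suppose that $|u|\ge\rho\ge2C_1$ somewhere on the orbit. Then $|u|\ge\rho/2$ everywhere on it. Hence $|z-q|\ge c\,(|\theta-\theta(q)|+\epsilon\rho)$ along the orbit, for $q\in Q\cap\gamma_j$ and some $c>0$. By Lemma~\ref{lem:decay} and \eqref{eq:scalar}, the increment of $u$ over the turn is at least
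\[
\mu_j/2-O(\rho^{-2}+\epsilon^2).
\]
For a large fixed $\rho$ and small $\epsilon$ this is positive, a contradiction.

Thus $|u|<\rho$ on the orbit. Enlarge $\rho$ so that all fixed points of $R_j$ lie in $(-\rho,\rho)$. A map sufficiently $C^1$-close to $R_j$ on $[-\rho,\rho]$ has exactly $k_j$ fixed points there. Lemma~\ref{lem:return} completes the proof.
\end{proof}

\section{The host II: the two kinds of plugs}\label{sec:hostB}

\subsection{Plain plugs with an exact count}

\begin{proof}[Proof of Proposition~\ref{prop:tuning}]
We use plain plugs of order $3$ in which $B$ is a polynomial of degree at most $3$ in $u$ alone.

\emph{Realizing the word.} Let $\kappa:=\int_\Rr(1+s^2)^{-3}ds$. For a letter $\operatorname{Fl}(p)$ take $B(u)=\delta\,p(u/\delta)/\kappa$. In the variables $r=u/\delta$ and $\tau=\kappa^{-1}\int_{-\infty}^s(1+t^2)^{-3}dt\in(0,1)$, the orbits satisfy $dr/d\tau=p(r)(1+O(\delta^2))$ for bounded $r$. So $\Phi(\delta r)/\delta\to\operatorname{Fl}(p)(r)$ locally uniformly as $\delta\to0$. Pad $W$ with identity letters to length $m-1$, and use the same small $\delta$ for all letters. We obtain $\Phi_2,\dots,\Phi_m$ such that $\id-\Phi_m\circ\dots\circ\Phi_2$ has $2k$ sign changes.

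\emph{Solving for the drift.} For the first plug let $B=b$ range over the unit ball in the four-dimensional space of polynomials of degree at most $3$. Let $R_{\mu,b}$ be the model return map with drift $\mu\in\Rr$. We have $\partial_\mu R_{\mu,b}>0$, and $R_{\mu,b}(u)-u-\mu$ is bounded. So there is a unique analytic function $M_b(u)$ of $(u,b)$ such that
\[
R_{\mu,b}(u)=u\iff\mu=M_b(u).
\]
Differentiation shows that such a fixed point is simple if and only if $M_b'(u)\ne0$. By \eqref{eq:plain}, $M_b$ is bounded and tends to $0$ as $|u|\to\infty$, uniformly in $b$.

The function $M_0$ has the sign of $\id-\Phi_m\circ\dots\circ\Phi_2$. So for some $\mu_0>0$ there are $k$ points with $M_0>2\mu_0$, separated from each other by points with $M_0<0$. This persists for small $b$. Fix a compact interval $I$ such that $|M_b|<\mu_0/2$ outside its interior for all $b$.

\emph{Making $M_b$ generic.} At $b=0$ we have $\Phi_1=\id$, and the derivative of $\Phi_1(u)$ in the direction $b$ is $b(u)\int_\Rr\Omega^{-3}ds$. Hence the curve $\Gamma_b(u):=\partial_bM_b(u)\in\Rr^4$ satisfies
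\[
\Gamma_0(u)=-w(u)\,(1,u,u^2,u^3)
\]
for a positive analytic function $w$. This is an injective immersion of $I$, and so is $\Gamma_b$ for small $b$.

Since $\Gamma_b'\ne0$, the map $(u,b)\mapsto M_b'(u)$ is a submersion. By Sard's theorem we can choose a small $b$ for which all critical points $u_i$ of $M_b$ in $I$ are nondegenerate. The critical values are then analytic functions of $b$, with pairwise distinct differentials $\Gamma_b(u_i)$. A further small change of $b$ makes these values pairwise distinct.

\emph{Choosing the drift.} The set $\{M_b>\mu\}$ has at least $k$ components for $\mu\in[\mu_0,2\mu_0]$, and it is empty for large $\mu$. As $\mu$ increases, the number of components changes only at critical values, and each time by exactly one. So there are exactly $k'$ components for some regular value $\mu\ge\mu_0$. Their $2k'$ endpoints are all the fixed points of $R_{\mu,b}$, and they are simple.
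\end{proof}

\subsection{Opening an arbitrary nest}

\begin{proof}[Proof of Proposition~\ref{prop:opening}]
Let $Y$ have degree at most $D$ and $k$ limit cycles. As in Lemma~\ref{lem:forest}(1), we may assume that it has at most $D^2$ singular points.

\emph{A common transversal.} Some singular point is surrounded by at least $k/D^2$ of the cycles. Take a ray from this point that is transversal to these cycles. The normal component of $Y$ along the ray is a nonzero polynomial of degree at most $D$ that vanishes at the vertex. Its zeros cut the ray into at most $D$ open transversal intervals. One of them meets at least $k/D^3$ of the cycles, each exactly once. Keep only these cycles. Inside this interval choose a compact segment $[z_1,z_2]$ containing the intersection points in its interior.

\emph{Cutting along the segment.} Identify $\Rr^2$ with $\mathbb C$ and put $\zeta=(z-z_1)/(z-z_2)$. The segment becomes the negative real axis, and the cycles avoid $\zeta=0,1,\infty$. After multiplication by $|\zeta-1|^{2D}$, the field is polynomial of degree at most $2D+2$ in $\operatorname{Re}\zeta,\operatorname{Im}\zeta$.

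Write $\zeta=ue^{i\phi}$ and multiply by $u$. We get $\dot\phi=f_1$ and $\dot u=f_2$, where $f_1,f_2$ are polynomials of degree $O(D)$ in $u,\cos\phi,\sin\phi$. The cycles meet $\phi=\pi$ at distinct points $u_i$. After reversing time if necessary, $f_1>0$ at these points.

Substitute $s=\tan(\phi/2)$ and multiply by a power of $1+s^2$. This gives a polynomial field $A_0\partial_s+B_0\partial_u$ of degree $O(D)$. For large $|s|$ and $u$ near $u_i$ it satisfies
\begin{equation}\label{eq:tail}
A_0>0,\qquad\frac{B_0}{A_0}=\frac{2f_2}{(1+s^2)f_1}=O(s^{-2}).
\end{equation}
Each cycle has become an orbit from $s=-\infty$ to $s=+\infty$. Near $u_i$, the map between the limits of $u$ at the two ends is the Poincar\'e map $\mathcal R$ of the cycle.

\emph{The plug.} Choose $e=O(D)$ with $2e-3\ge\deg A_0,\deg B_0$. For $\kappa>0$ consider the plug $(A_0/\kappa,B_0/\kappa)$, with transition map $\Phi$. It has the same oriented orbits as $(A_0+\kappa\Omega^e)\partial_s+B_0\partial_u$. By \eqref{eq:tail}, near $u_i$ the coordinate $u$ varies by $O(1/S)$ on the tails $|s|\ge S$, uniformly in $\kappa$. Between the tails the orbits depend continuously on $\kappa\ge0$. Hence $\Phi\to\mathcal R$ uniformly near each $u_i$ as $\kappa\to0$.

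Choose disjoint small intervals around the $u_i$. On each of them $\mathcal R-\id$ vanishes at $u_i$, but not identically. After the reflection $u\mapsto-u$ if necessary, it takes a negative value on at least half of the intervals. So there is $\mu_0>0$ such that, for small $\kappa$, the function $\Phi-\id$ takes values above $-\mu_0$ and below $-2\mu_0$ on each of these intervals. By Sard's theorem, choose $\mu\in(\mu_0,2\mu_0)$ such that $-\mu$ is a regular value of $\Phi-\id$. Then $T_\mu\circ\Phi$ has a simple fixed point in each of at least $k/(2D^3)$ intervals.
\end{proof}

\end{document}
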